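\documentclass[11pt]{amsart}

\usepackage{amssymb, amsmath, mathrsfs}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\spec}{spec}
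\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Curves of eigenvalues on the quantized torus]
{Non-selfadjoint operators on the quantized torus and curves of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the $N\times N$ matrix obtained by quantizing a complex valued
trigonometric polynomial on the two-torus. We show that, for a generic
polynomial of any given degree, the eigenvalues gather on curves as
$N\to\infty$. Outside finitely many points, every limit of the spectra is a
locally finite union of analytic arcs, and both the arcs and the density of
eigenvalues on them are given by complex action integrals. In particular, the
Weyl law, which holds after a small random perturbation, fails for the
unperturbed matrices along every subsequence. The symbol is not assumed to be
close to a real one.
\end{abstract}

\maketitle

\section{Introduction}

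Let $N\in\mathbb{N}$, $q:=\e^{2\pi i/N}$, and denote by $\Lambda_N$ the set of
$N$th roots of unity. On $\C^{\Lambda_N}$ we have the unitaries
$(U\psi)(x):=x\psi(x)$ and $(V\psi)(x):=\psi(x/q)$. Fix $m,n\geq1$ and a Laurent
polynomial
\begin{equation}
f(x,y)=\sum_{\abs{j}\leq m,\ \abs{k}\leq n}c_{jk}\,x^jy^k,\qquad c_{jk}\in\C,
\end{equation}
which we also view as a function on the torus $\abs{x}=\abs{y}=1$. Consider its
quantization,
\begin{equation}\label{eq_op}
T_N:=\sum_{\abs{j}\leq m,\ \abs{k}\leq n}c_{jk}(1/N)\,V^kU^j .
\end{equation}
Here, the $c_{jk}(h)$ are any functions holomorphic near $h=0$ with
$c_{jk}(0)=c_{jk}$. This freedom covers the Weyl and the Berezin--Toeplitz
quantizations. We write $\mu_N$ for the probability measure giving mass $1/N$ to
each eigenvalue of $T_N$, counted with algebraic multiplicity.

The matrices (\ref{eq_op}) are the finite dimensional versions of Harper's
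operator and its relatives. In numerical analysis they are known as twisted
Toeplitz matrices \cite{TC}. For real $f$ and selfadjoint $T_N$, the measures
$\mu_N$ obey the Weyl law: they converge to the image under $f$ of the Haar
measure of the torus. For complex $f$, that image typically fills a planar
region, throughout which the resolvent is very large \cite{BU,TC}. Christiansen
and Zworski \cite{CZ} and Vogel \cite{Vo} proved that the Weyl law holds once a
small random matrix is added to $T_N$.

The eigenvalues of $T_N$ itself look quite different. For the symbol
$\cos\theta+i\cos\xi$ they lie on the two diagonals of a square, a picture known
as the Scottish flag \cite{TC}. Such examples, and the complex WKB analysis of
second order differential equations, lead one to expect that the unperturbed
eigenvalues concentrate on curves determined by complex classical mechanics. To
our knowledge, this has been established only for special symbols and in
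perturbative regimes (see Sec.~\ref{subsec_hist}). In this article we prove it
for generic trigonometric polynomials of every degree.

The classical objects involved are the following. For $E\in\C$, let
$C_E\subset\PP^1\times\PP^1$ be the curve of bidegree $(2m,2n)$ defined by
$x^my^n(f-E)$. If one of these curves is smooth, then $C_E$ is a smooth
connected curve of genus $g=(2m-1)(2n-1)$ for all $E$ outside a finite set $Z$.
Over a disk in $\C\setminus Z$ the groups $H_1(C_E,\Z)$ are identified with each
other. Each class $\gamma$ then has a holomorphic \emph{action} $I_\gamma(E)$,
defined up to a constant by
\begin{equation}\label{eq_action}
I_\gamma'(E)=\frac{1}{2\pi i}\oint_\gamma\frac{\ud x}{xy\,\partial_yf}.
\end{equation}

\begin{definition}
The symbol $f$ is \emph{admissible} if some $C_E$ is smooth and $I_\gamma$ is
non-constant for every $\gamma\neq0$.
\end{definition}

For given $m,n$, all symbols outside a proper algebraic subset of the space of
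coefficients are admissible. An explicit sufficient condition is given in
Proposition~\ref{prop_generic}. Our main result is:

\begin{theorem}\label{thm_main}
Let $f$ be admissible. Every sequence $N\to\infty$ has a subsequence for which
there are a set $\Gamma\subset\C\setminus Z$ and a probability measure $\mu$
with the following properties.
\begin{itemize}
\item[(i)] $\spec(T_N)\cup Z\to\Gamma\cup Z$ in the Hausdorff metric,
$\mu_N\to\mu$ weakly, and $\Gamma=\supp\mu\setminus Z$.
\item[(ii)] Near each point of $\C\setminus Z$ there are finitely many classes
$\gamma\in H_1(C_E,\Z)$ and constants $a_\gamma\in\R$ such that
\begin{equation}\label{eq_main}
\int\log\abs{E-E'}\,\ud\mu(E')=\max_\gamma\big(a_\gamma+\re I_\gamma(E)\big).
\end{equation}
\item[(iii)] $\Gamma$ is a locally finite union of real analytic arcs in
$\C\setminus Z$. For each arc there is a class $\gamma\neq0$ such that, on the
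arc, $\re I_\gamma$ is constant and $\mu=\frac{1}{2\pi}\abs{\ud I_\gamma}$.
\end{itemize}
\end{theorem}

For the full sequence of matrices this yields

\begin{coro}\label{coro_main}
If $f$ is admissible, then
\begin{equation}\label{eq_area}
\lim_{\delta\to0}\ \limsup_{N\to\infty}\
\mathrm{area}\{E:\mathrm{dist}(E,\spec(T_N))<\delta\}=0,
\end{equation}
and every limit point of $(\mu_N)$ is singular with respect to area. If,
moreover, the Jacobian of $f$ as a map from the torus to $\C$ is not identically
zero, then the Weyl law fails along every subsequence.
\end{coro}

\begin{remark}
\begin{enumerate}
\item Part (i) concerns all eigenvalues. Away from $Z$ there are no outliers.
\item For $m=n=1$ the curves are elliptic, and admissibility only asks that one
of them be smooth. This includes Harper's symbol $\cos\theta+\lambda\cos\xi$ for
every complex $\lambda\neq0$.
\item Part (iii) is a Bohr--Sommerfeld rule for complex cycles. The theorem does
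not say which cycles occur. We also do not prove that $\Gamma$ is independent of
the subsequence, and we make no claim about the shape of $\Gamma$ or the mass of
$\mu$ at the points of $Z$.
\item That $f$ is a polynomial enters through the compactness of $C_E$ and of
its Jacobian. Symbols for which every $C_E$ is singular are not covered.
\end{enumerate}
\end{remark}

The eigenvalue equation for $T_N$ is a difference equation of order $2n$, and a
direct WKB analysis would have to control its Stokes curves globally. We avoid
this. The main ingredient of the proof is that $\det(T_N-E)$ is the restriction
of a holomorphic function $D_N$ on a $2g$-dimensional manifold of difference
equations. On the scale $1/N$ this manifold looks like $(\C^*)^{2g}$, with the
exponentials of $N$ times the actions as coordinates. A maximum principle shows
that $D_N$ grows at most polynomially in these coordinates. It is therefore
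close to a Laurent polynomial of bounded degree
(Proposition~\ref{prop_laurent}). Where one monomial dominates there are no
eigenvalues, and the domains of different monomials meet along the arcs.

The paper is organized as follows. Section~\ref{sec_prelim} collects the facts
on algebraic curves that we need. The function $D_N$ is constructed in
Sec.~\ref{sec_family}, with one deformation argument deferred to
Appendix~\ref{app_moduli}. Section~\ref{sec_actions} introduces the action
coordinates, Sec.~\ref{sec_max} contains the growth estimate, and
Sec.~\ref{sec_laurent} derives the Laurent expansion and its consequences on the
macroscopic scale. Theorem~\ref{thm_main} is proved in Sec.~\ref{sec_proof}.
Finally, Sec.~\ref{sec_generic} shows that admissible symbols are generic.

\subsection{Relation to earlier work}\label{subsec_hist}

For second order differential operators with analytic coefficients, curves of
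eigenvalues have been obtained in many cases by the complex WKB method, see
e.g.\ \cite{Sh}. The method was adapted to Harper's equation by Buslaev and
Fedotov \cite{BF}. For equations of higher order, crossings of Stokes curves
create new ones \cite{BNR}, which is the main obstacle to a general result along
these lines. The closest results for general analytic symbols that we know of
are the Bohr--Sommerfeld rules of Rouby \cite{Ro} and of Deleporte and Le Floch
\cite{DL}. They locate individual eigenvalues, but require the symbol to be a
small perturbation of a real one.

Several ideas used below come from elsewhere. Exponentials of corrected actions
are the Voros symbols of exact WKB theory \cite{Vor}. That monodromy invariants
of differential equations should be Laurent polynomials in them is part of the
theory of spectral networks of Gaiotto, Moore and Neitzke \cite{GMN}; growth
rates of monodromy were studied earlier by Simpson \cite{Si}. Arinkin \cite{Ar}
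described connections with a formal small parameter by line bundles with
connection on the spectral curve, and Lemma~\ref{lem_torus} is a first order
analogue for difference equations. Viewing such equations as deformations of
sheaves on a surface is standard in noncommutative geometry \cite{NS,Ra}.

The passage from finitely many Fourier modes to a convex function with integer
slopes is the mechanism behind Avila's quantization of the acceleration
\cite{Av}. Jitomirskaya and Marx \cite{JM} used it to extend Chambers' formula
\cite{Ch} to analytic potentials. In those works the periodic variable is the
phase of the operator. Here the periodic variables are the actions, which is why
we obtain information about the dependence on $E$.

\section{Preliminaries}\label{sec_prelim}

Set $d_1:=2m$ and $d_2:=2n$. Let $\mathcal{P}_{a,b}$ denote the polynomials of
degree at most $a$ in $x$ and at most $b$ in $y$. A monomial $x^jy^k$ in
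$\mathcal{P}_{d_1,d_2}$ is \emph{interior} if $0<j<d_1$ and $0<k<d_2$. The other
$2d_1+2d_2$ monomials are \emph{boundary} monomials. We identify the span of the
interior monomials with $\C^g$.

Until Sec.~\ref{sec_proof}, fix $E_0\in\C\setminus Z$. For small $h\in\C$ and
$b\in\C^g$, put
\begin{equation}
P_{h,b}:=\sum_{j,k}c_{jk}(h)\,x^{j+m}y^{k+n}-E_0\,x^my^n+b .
\end{equation}
Let $C_b\subset\PP^1\times\PP^1$ be the smooth curve defined by $P_{0,b}$. The
energy $E$ corresponds to $b_E:=(E_0-E)x^my^n$. We write $J_b$ for the compact
complex torus of line bundles on $C_b$ of degree
\begin{equation}
k_0:=\deg\mathcal{O}_{C_b}(d_1-1,d_2-1)=2d_1d_2-d_1-d_2 .
\end{equation}
Since $k_0>2g-2$, these bundles and their positive twists have no $H^1$.

Choose smooth loops $\gamma_1,\dots,\gamma_{2g}$ forming a basis of
$H_1(C_0,\Z)$, and use it to identify this group with $\Z^{2g}$. We arrange that
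their projections to the $x$-line avoid $0$, $\infty$, the branch values, and
the projections of the points with $y\in\{0,\infty\}$. Lifting the same
projections to $C_b$, and continuing a fixed branch of $\log y$ along each
parametrized loop, we set
\begin{equation}\label{eq_I}
I_j(b):=\frac{1}{2\pi i}\int_{\gamma_j}\log y\,\frac{\ud x}{x}-\mathrm{const},
\qquad I:=(I_1,\dots,I_{2g}),
\end{equation}
with the constants chosen so that $I(0)=0$. Differentiating in the direction
$s\in\C^g$,
\begin{equation}
\ud I_j(s)=-\frac{1}{2\pi i}\oint_{\gamma_j}\omega_s,\qquad
\omega_s:=\frac{s\,\ud x}{xy\,\partial_yP_{0,b}} .
\end{equation}
In particular, $\gamma\cdot I(b_E)$ is the action $I_\gamma(E)$ of
(\ref{eq_action}). The following is classical, see e.g.\ \cite{ACGH}.

\begin{fact}\label{fact_curves}
\begin{itemize}
\item[(i)] The map $s\mapsto\omega_s$ is an isomorphism from $\C^g$ onto the
holomorphic differentials on $C_b$.
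\item[(ii)] A holomorphic differential with real periods vanishes. Hence
$\re\ud I:\C^g\to\R^{2g}$ is an isomorphism, and
$\C^{2g}/(\ud I(\C^g)+2\pi i\Z^{2g})$ is a compact complex torus.
\item[(iii)] Let $\mathscr{L}$ be a Poincar\'e bundle on $C_b\times J_b$.
Evaluating $c_1(\mathscr{L})$ on products of loops gives a unimodular pairing
$H_1(C_b,\Z)\times H_1(J_b,\Z)\to\Z$.
\end{itemize}
\end{fact}

\section{An extension of the characteristic polynomial}\label{sec_family}

We need a class of difference equations which, in the limit $q\to1$, contains
every line bundle in $J_b$. In this section $q\in\C^*$ is arbitrary.

\begin{definition}
A \emph{$q$-system} consists of vector spaces $W_{ij}$, $i,j\in\{0,1\}$, with
$\dim W_{ij}=d_1d_2+id_2+jd_1$, and linear maps $X_0,X_1:W_{0j}\to W_{1j}$ and
$Y_0,Y_1:W_{i0}\to W_{i1}$, such that
\begin{equation}\label{eq_rel}
Y_lX_k=q^{kl}X_kY_l\quad\text{on }W_{00},\qquad k,l\in\{0,1\}.
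\end{equation}
We also require $X_0$ and $X_1-xX_0$ to be injective for all $x\in\C$, which is
an open condition.
\end{definition}

A $q$-system determines two holomorphic vector bundles of rank $d_2$ on $\PP^1$,
\begin{equation}
\F_j(x):=\coker(X_1-xX_0:W_{0j}\to W_{1j}),\qquad\F_j(\infty):=\coker(-X_0).
\end{equation}
By (\ref{eq_rel}), $Y_0$ and $Y_1$ induce maps
\begin{equation}
Y_0(x):\F_0(x)\to\F_1(x),\qquad Y_1(x):\F_0(qx)\to\F_1(x).
\end{equation}
The associated difference equation is $Y_1(x)\psi(qx)=Y_0(x)\psi(x)$. There are
two basic examples.

\emph{Line bundles.} Let $L$ have degree $k_0$ on a smooth curve $C$ of bidegree
$(d_1,d_2)$. Take $W_{ij}:=H^0(L(i,j))$, and let $X_k,Y_l$ be multiplication by
the homogeneous coordinates of the two factors. This is a $1$-system, denoted
$W(L)$. Since $H^1$ vanishes, $\F_j(x)$ is the space of sections of $L(1,j)$
over the fiber of $C$ above $x$. Therefore $Y_1(x)-yY_0(x)$ is singular
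precisely when $(x,y)\in C$. If $x$ is not a branch value, its kernel is then
the fiber of $L(1,0)$ at $(x,y)$.

\emph{Scalar equations.} Let $P\in\mathcal{P}_{d_1,d_2}$ define a smooth curve
$C$. Take
\[
W_{00}=\mathcal{P}_{d_1-1,d_2-1},\quad W_{10}=\mathcal{P}_{d_1,d_2-1},\quad
W_{01}=\mathcal{P}_{d_1-1,d_2},\quad W_{11}=\mathcal{P}_{d_1,d_2}/\C P .
\]
Let $X_0,Y_0$ be the natural maps, $X_1\phi:=x\phi$, and
$(Y_1\phi)(x,y):=y\phi(qx,y)$. This is a $q$-system, denoted $W_q(P)$.
Restricting polynomials to $C$ and comparing dimensions shows that
$W_1(P)\cong W(\mathcal{O}_C(d_1-1,d_2-1))$.

\begin{prop}\label{prop_family}
There are a complex manifold $\cN$ and a holomorphic submersion $h:\cN\to\C$,
with fibers $\cN_h$ of dimension $2g$, such that:
\begin{itemize}
\item[(i)] The points of $\cN_h$ are isomorphism classes of
$\e^{2\pi ih}$-systems. Locally on $\cN$, representatives can be chosen
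holomorphically.
\item[(ii)] The map $L\mapsto W(L)$ identifies a neighborhood of $J_0$ in
$\{(b,L):L\in J_b\}$ with $\cN_0$.
\item[(iii)] $\sigma(h,b):=W_{\exp(2\pi ih)}(P_{h,b})\in\cN_h$ is defined and
holomorphic near $(0,0)$.
\item[(iv)] There are holomorphic functions $D_N$ on $\cN_{1/N}$ such that
$\frac1N\log\abs{D_N}$ is bounded above on compact subsets of $\cN$, uniformly
in $N$, and
\begin{equation}\label{eq_restr}
\abs{\det(T_N-E)}=\kappa(1/N)^N\,\abs{D_N(\sigma(1/N,b_E))} .
\end{equation}
The function $\kappa$ is positive, continuous near $0$, and independent of $E$.
\end{itemize}
\end{prop}

The proof uses the following lemma, established in Appendix~\ref{app_moduli}.

\begin{lemma}\label{lem_moduli}
The isomorphism classes of pairs $(h,\e^{2\pi ih}\text{-system})$ in a suitable
neighborhood of $\{(0,W(L)):L\in J_0\}$ form a complex manifold $\mathcal{M}$ on
which $h$ is a submersion. Holomorphic families induce holomorphic maps to
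$\mathcal{M}$, and there are local holomorphic representatives. The map
$(C,L)\mapsto W(L)$ identifies $\mathcal{M}_0$ with a neighborhood of $J_0$ in
the manifold of all pairs consisting of a smooth curve of bidegree $(d_1,d_2)$
and a line bundle of degree $k_0$ on it.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop_family}]
Volume forms on the four spaces $W_{ij}$ induce volume forms on the cokernels
$\F_j(x)$, holomorphic in $x\in\C$. We may thus form
\begin{equation}\label{eq_four}
\det Y_1(x),\quad\det Y_0(x),\quad\det(Y_1(0)-yY_0(0)),\quad
\det(Y_1(\infty)-yY_0(\infty)).
\end{equation}
Let $\beta\in\C^{2d_1+2d_2}$ consist of the Taylor coefficients of
$1,x,\dots,x^{d_1}$ in the first two functions, and those of
$y,\dots,y^{d_2-1}$ in the last two. For $h=1/N$, consider also
\begin{equation}
\mathcal{D}_N:\bigoplus_{x\in\Lambda_N}\F_0(x)\to\bigoplus_{x\in\Lambda_N}\F_1(x),
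\qquad(\mathcal{D}_N\psi)(x):=Y_1(x)\psi(qx)-Y_0(x)\psi(x).
\end{equation}
A change of the volume forms multiplies $\beta$ by a scalar $\lambda$, and
$\det\mathcal{D}_N$ by $\lambda^N$.

For $W(L)$, the function $\det(Y_1(x)-yY_0(x))$ belongs to
$\mathcal{P}_{d_1,d_2}$, and its coefficient of $x^{d_1}$ is the last function
in (\ref{eq_four}). Indeed, replacing $X_1-xX_0$ by $x^{-1}X_1-X_0$ in the
definition of the volume forms divides it by $x^{d_1}$, because
$\dim W_{01}-\dim W_{00}=d_1$. Its zero set is $C$, so it is an equation of $C$,
and $\beta$ is the vector of its boundary coefficients.

For $W_q(P)$, write $P=\sum_kP_k(x)y^k$ and use the volume forms given by the
monomials and by $P$. Then $\F_0(x)$ consists of the polynomials in $y$ of
degree less than $d_2$, and $\F_1(x)$ of those of degree at most $d_2$, modulo
$P(x,\cdot)$. Up to signs, the first three functions in (\ref{eq_four}) are
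$P_0(x)$, $P_{d_2}(x)$ and $P(0,y)$. The fourth is the coefficient of $x^{d_1}$
in $q^{d_1d_2}P(x,q^{-d_1}y)$. Thus $\beta$ depends only on $q$ and the boundary
coefficients of $P$. Moreover, $\pm\det\mathcal{D}_N$ is the determinant of
\[
(\psi_0,\dots,\psi_{d_2-1},\phi)\mapsto
\big(V^{-1}\psi_{k-1}-\psi_k+P_k(U)\phi\big)_{0\leq k\leq d_2},
\qquad\psi_{-1}=\psi_{d_2}=0 .
\]
Multiplying the $k$th row by $V^k$ and adding the rows eliminates the $\psi_k$.
Hence
\begin{equation}\label{eq_scalardet}
\det\mathcal{D}_N=\pm\det\sum_kV^kP_k(U).
\end{equation}
For $P=P_{1/N,b_E}$, the matrix on the right is $V^n(T_N-E)U^m$.

Choose a component $\beta_0$ of $\beta$ corresponding to a non-zero boundary
coefficient of $P_{0,0}$. Shrink $\mathcal{M}$ so that $\beta_0\neq0$ on it.
Then $\beta/\beta_0$ is a holomorphic map on $\mathcal{M}$, and its value $B(h)$
at $\sigma(h,b)$ does not depend on $b$. Near $J_0$, we define
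\begin{equation}
\cN:=\{\beta/\beta_0=B(h)\},\qquad D_N:=\beta_0^{-N}\det\mathcal{D}_N .
\end{equation}
On $\mathcal{M}_0$, these $2d_1+2d_2-1$ equations prescribe the boundary
coefficients of the curve up to a common factor. They have independent
differentials and select the curves $C_b$. This proves (i)--(iii).

Formula (\ref{eq_restr}) follows from (\ref{eq_scalardet}), with
$\kappa=\abs{\beta_0}$. Finally, locally on $\cN$, the bundles $\F_j$ have
frames over the unit circle depending continuously on the system. In these
frames $\mathcal{D}_N$ is a matrix of size $Nd_2$ with bounded norm, which gives
the upper bound in (iv).
\end{proof}

\section{Action coordinates}\label{sec_actions}

We now extend the actions from $\cN_0$ to $\cN$. After shrinking $\cN$, cover it
by finitely many small charts $O_a$ centered at points of $J_0$. In $O_a$ we use
coordinates $(h,b^a,z)$, where $b^a=b$ on $\cN_0$ and $z$ is a coordinate along
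$J_b$. Error terms refer to $h\to0$ and are uniform on compact subsets of the
charts or their overlaps. Being holomorphic, they may be differentiated.

\begin{lemma}\label{lem_actions}
There are holomorphic maps $I^a:O_a\to\C^{2g}$, equal to $I(b)$ on $\cN_0$, such
that on overlaps
\begin{equation}\label{eq_overlap}
I^{a'}-I^a=2\pi ih\,n_{aa'}+O(h^2),
\end{equation}
with locally constant $n_{aa'}\in\Z^{2g}$. For small $b$, the $2g$ components of
the cocycle $(n_{aa'})$ represent a basis of $H^1(J_b,\Z)$.
\end{lemma}

\begin{proof}
On $O_a$, choose holomorphic representatives, and a frame of $\F_0$ over a large
disk in the $x$-plane, holomorphic in all variables. Let $A(x)$ be the matrix of
$Y_0(x)^{-1}Y_1(x):\F_0(qx)\to\F_0(x)$. At the center of the chart, the
$y$-coordinate of $\gamma_j$ is a simple non-zero eigenvalue of $A(x)$ along the
projection of $\gamma_j$. It continues to a simple eigenvalue $y$ on the whole
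chart. Choose right and left eigenvectors $v,v^*$ with $v^*v=1$, smooth and
periodic along the loop and holomorphic on $O_a$. With the constant from
(\ref{eq_I}), set
\begin{equation}\label{eq_voros}
I_j^a:=\frac{1}{2\pi i}\int_{\gamma_j}\log y\,\frac{\ud x}{x}
+h\oint_{\gamma_j}v^*\ud v-\mathrm{const}.
\end{equation}

On an overlap, the two frames differ by a holomorphic matrix $G(x)$. Marking the
objects of the second chart by a tilde,
\[
\tilde A(x)=G(x)^{-1}A(x)G(qx)
=G^{-1}A\,\big(1+2\pi ih\,xG'G^{-1}+O(h^2)\big)G .
\]
First order perturbation theory gives
\[
\log\tilde y=\log y+2\pi ih\,v^*xG'G^{-1}v+O(h^2).
\]
So the first term in (\ref{eq_voros}) changes by
$h\oint v^*(\ud G)G^{-1}v+O(h^2)$. Next, $\tilde v=\lambda G^{-1}v+O(h)$ and
$\tilde v^*=\lambda^{-1}v^*G+O(h)$ for a non-vanishing function $\lambda$ on the
loop, whence
\[
\oint\tilde v^*\ud\tilde v=\oint v^*\ud v-\oint v^*(\ud G)G^{-1}v
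+\oint\frac{\ud\lambda}{\lambda}+O(h).
\]
The terms containing $G$ cancel. This proves (\ref{eq_overlap}), the $j$th
component of $n_{aa'}$ being the winding number of $\lambda$.

At $h=0$, the vector $v$ trivializes $\mathscr{L}(1,0)$ over
$\gamma_j\times(O_a\cap J_b)$. This identification is unique up to scalars
constant along $\gamma_j$, which do not affect winding numbers. Consequently,
the $j$th component of the cocycle, evaluated on a loop $c$ in $J_b$, is the
degree of $\mathscr{L}$ on $\gamma_j\times c$, up to sign. The last claim now
follows from Fact~\ref{fact_curves} (iii).
\end{proof}

We next magnify $\cN_h$ near a fixed small $b_*$. Expand
\begin{equation}\label{eq_expand}
b^{a'}=b^a+h\,p_{aa'}(b^a,z)+O(h^2),\qquad I^a=I(b^a)+h\,w_a(b^a,z)+O(h^2).
\end{equation}
Let $\mathcal{X}(b_*)$ be the principal $\C^g$-bundle over $J_{b_*}$ with local
coordinates $(s^a,z)$ and transition rule $s^{a'}=s^a+p_{aa'}(b_*,z)$. This rule
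is the limit, as $h\to0$, of the transition maps of $\cN_h$ in the coordinates
$s^a=(b^a-b_*)/h$. By (\ref{eq_overlap}), the local maps
\begin{equation}
\zeta:=\ud I_{b_*}(s^a)+w_a(b_*,z)\in\C^{2g}
\end{equation}
agree modulo $2\pi i\Z^{2g}$.

\begin{lemma}\label{lem_torus}
The map $(\e^{\zeta_1},\dots,\e^{\zeta_{2g}}):\mathcal{X}(b_*)\to(\C^*)^{2g}$ is
biholomorphic.
\end{lemma}

\begin{proof}
Through $\ud I_{b_*}$, the group $\C^{2g}/2\pi i\Z^{2g}$ is a principal
$\C^g$-bundle over the compact torus of Fact~\ref{fact_curves} (ii). Our map is
$\C^g$-equivariant, so it suffices to show that the induced holomorphic map from
$J_{b_*}$ to that torus is an isomorphism. It pulls the standard basis of
$H^1(\cdot,\Z)$ back to the classes of $(n_{aa'})$, up to sign, and these form a
basis by Lemma~\ref{lem_actions}. A holomorphic map between compact complex tori
is affine, so the claim follows.
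\end{proof}

In the coordinates $(Nb^a,z)$ on $\cN_{1/N}$, the Jacobian matrix of $NI^a$
differs by $O(1/N)$ from that of $\zeta$ on $\mathcal{X}(b^a)$. Hence, for large
$N$:
\begin{equation}\label{eq_coord}
\begin{gathered}
NI^a\text{ is a local coordinate system on }\cN_{1/N},\\
\text{and }(b^a,z)\text{ has bounded first derivatives with respect to it.}
\end{gathered}
\end{equation}

\section{A growth estimate}\label{sec_max}

The real parts of the actions can be patched together with a very small error.
Let $\cK$ be a small compact neighborhood of $J_0$ in $\cN$. Take smooth
functions $\chi_a$, compactly supported in $O_a$, with sum one near $\cK$, and
set
\begin{equation}
t:=\sum_a\chi_a\re I^a\in\R^{2g}.
\end{equation}
For real $h$, the first term on the right of (\ref{eq_overlap}) is purely
imaginary. Thus, on $\cN_{1/N}$,
\begin{equation}\label{eq_patch}
t=\re I^a+O(N^{-2}),
\end{equation}
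and the same bound holds for the first two derivatives of the error in
$(b^a,z)$.

On $\cN_0$ we have $t=\re I(b)$, which by Fact~\ref{fact_curves} (ii) is a
diffeomorphism in $b$ near $0$. We can therefore fix $r_0>0$ so that the tori
$J_b$ with $\abs{\re I(b)}\leq4r_0$, and for large $N$ the compact sets
\[
\cK_N:=\{\rho\in\cK\cap\cN_{1/N}:\abs{t(\rho)}\leq4r_0\},
\]
lie in the interior of $\cK$. Considering $t(\sigma(1/N,\cdot))$, we may also
assume that $t(\cK_N)$ is the whole ball of radius $4r_0$. For
$\abs{t_0}\leq r_0$, define
\begin{equation}
u_N:=\frac1N\log\abs{D_N},\qquad
S_N(t_0):=\max\{u_N(\rho):\rho\in\cK_N,\ \abs{t(\rho)-t_0}\leq1/N\}.
\end{equation}

\begin{prop}\label{prop_lip}
There is $K$ such that for all large $N$ and all $\abs{t_0}\leq r_0$ one has
$\abs{S_N(t_0)}\leq K$ and
\begin{equation}\label{eq_lip}
u_N\leq S_N(t_0)+K\abs{t-t_0}\qquad\text{on }\cK_N\cap\{\abs{t-t_0}\leq3r_0\}.
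\end{equation}
In particular, $\abs{S_N(t_0)-S_N(t_1)}\leq K(\abs{t_0-t_1}+1/N)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop_family} (iv), $u_N<M$ on $\cK_N$ for some $M$
independent of $N$. For a large constant $A$, put
$\varphi(r):=(1-\e^{-Ar})/(1-\e^{-3Ar_0})$, so that $\varphi''=-A\varphi'$. We
claim that for every real $c$ with $S_N(t_0)\leq c<M$,
\begin{equation}\label{eq_barrier}
u_N\leq c+(M-c)\,\varphi(\abs{t-t_0})\qquad
\text{on }\cK_N\cap\{\abs{t-t_0}\leq3r_0\}.
\end{equation}

If not, the difference of the two sides has a positive maximum at some point
$\rho$. There $D_N(\rho)\neq0$, and $r:=\abs{t(\rho)-t_0}$ lies in
$(1/N,3r_0)$. Let $\nu:=(t(\rho)-t_0)/r$. By (\ref{eq_coord}), there is a
holomorphic curve $\lambda\mapsto\rho(\lambda)$ through $\rho$ with
\[
NI^a(\rho(\lambda))=NI^a(\rho)+\lambda\nu,
\]
and its velocity in the coordinates $(b^a,z)$ is bounded. The Laplacian of a
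function composed with a holomorphic curve involves only the first derivative of
the curve. Hence (\ref{eq_patch}) gives, at $\lambda=\lambda_1+i\lambda_2=0$,
\[
\partial_{\lambda_1}t=\nu/N+O(N^{-2}),\qquad
\partial_{\lambda_2}t=O(N^{-2}),\qquad\Delta_\lambda t=O(N^{-2}).
\]
The Hessian of $\varphi(\abs{\,\cdot-t_0})$ equals $\varphi''(r)$ in the
direction $\nu$, and $\varphi'(r)/r\leq N\varphi'(r)$ in the orthogonal
directions. It follows that
\[
\Delta_\lambda\,\varphi(\abs{t-t_0})
=\frac{\varphi'(r)}{N^2}\Big(-A\big(1+O(1/N)\big)+O(1)\Big),
\]
with implied constants independent of $A$. For a fixed large $A$, this is
negative. Since $u_N(\rho(\lambda))$ is harmonic near $0$, the difference has
positive Laplacian at a maximum, which is impossible. This proves
(\ref{eq_barrier}).

Choose $\delta>0$ so that $\sigma(1/N,b_E)\in\cK_N\cap\{\abs{t}\leq r_0\}$ for
$\abs{E-E_0}\leq\delta$ and large $N$. By Cauchy's inequality for the leading
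coefficient, $\abs{\det(T_N-E)}\geq\delta^N$ for some such $E$. Now
(\ref{eq_restr}) and (\ref{eq_barrier}) show that $c+(M-c)\varphi(2r_0)$ is
bounded below. As $\varphi(2r_0)<1$, so is $S_N(t_0)$. Taking $c=S_N(t_0)$ and
using $\varphi(r)\leq\varphi'(0)r$, we obtain (\ref{eq_lip}).
\end{proof}

\section{Laurent polynomials and integer slopes}\label{sec_laurent}

Let $t_N\to t_*$ along a sequence of $N$, with $\abs{t_*}<r_0$. Define
$b_N\to b_*$ by $\re I(b_N)=t_N$, and use on $\cN_{1/N}$ the coordinates
$(s^a,z)$, where $s^a:=N(b^a-b_N)$. By (\ref{eq_expand}) and (\ref{eq_patch}),
the transition maps converge to those of $\mathcal{X}(b_*)$, and
\begin{equation}\label{eq_tconv}
N(t-t_N)\to\re\zeta,
\end{equation}
locally uniformly in each chart. For fixed $R$, the sets
$\cK_N\cap\{N\abs{t-t_N}\leq R\}$ are covered by compact subsets of these charts
that do not depend on $N$.

\begin{prop}\label{prop_laurent}
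Along a subsequence, $\e^{-NS_N(t_N)}D_N$ converges, locally uniformly in each
chart, to a non-zero function of the form
\begin{equation}\label{eq_laurent}
F=\sum_{\gamma\in\Z^{2g},\ \abs{\gamma}\leq K}F_\gamma\,\e^{\gamma\cdot\zeta}.
\end{equation}
Moreover, with $K_0$ depending only on $K$ and $g$, for every $\tau\in\R^{2g}$,
\begin{equation}\label{eq_trop}
\Big\lvert\lim N\big(S_N(t_N+\tau/N)-S_N(t_N)\big)
-\max_\gamma\big(\log\abs{F_\gamma}+\gamma\cdot\tau\big)\Big\rvert\leq K_0 .
\end{equation}
\end{prop}

\begin{proof}
By (\ref{eq_lip}), the normalized functions are bounded by
$\exp(KN\abs{t-t_N})$. Montel's theorem gives limits in each chart. They agree
on overlaps, so they define a holomorphic function $F$ on $\mathcal{X}(b_*)$
with $\abs{F}\leq\e^{K\abs{\re\zeta}}$. By Lemma~\ref{lem_torus}, $F$ has a
Laurent expansion on $(\C^*)^{2g}$. Cauchy's inequalities give
$\abs{F_\gamma}\e^{\gamma\cdot\tau}\leq\e^{K\abs{\tau}}$ for all $\tau$, whence
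$F_\gamma=0$ for $\abs{\gamma}>K$.

By (\ref{eq_tconv}), the limit in (\ref{eq_trop}) is the maximum of
$\log\abs{F}$ over the compact set $\{\abs{\re\zeta-\tau}\leq1\}$. For $\tau=0$
this shows $F\neq0$. Finally, the maximum of $\abs{F}$ over $\{\re\zeta=\tau\}$
lies between the largest of the numbers $\abs{F_\gamma}\e^{\gamma\cdot\tau}$ and
their sum. This proves (\ref{eq_trop}).
\end{proof}

Proposition~\ref{prop_laurent} describes $S_N$ only on the scale $1/N$. Since
the slopes are integers, however, the errors cannot accumulate.

\begin{prop}\label{prop_slopes}
Suppose that $S_N\to S$ uniformly along a sequence of $N$.
\begin{itemize}
\item[(i)] There are a finite set $\mathcal{A}\subset\Z^{2g}$ and constants
$a_\gamma$ such that
\begin{equation}
S(t)=\max_{\gamma\in\mathcal{A}}(a_\gamma+\gamma\cdot t),\qquad\abs{t}<r_0/2 .
\end{equation}
\item[(ii)] Let $\rho_N\in\cK_N$ and $t(\rho_N)\to t_*$, where
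$\abs{t_*}<r_0/2$ and $S$ is affine near $t_*$. Then $D_N(\rho_N)\neq0$ for
large $N$, and $u_N(\rho_N)\to S(t_*)$.
\end{itemize}
\end{prop}

\begin{proof}
Fix $\nu\in\Z^{2g}\setminus\{0\}$, and $R$ so large that
$\epsilon:=3K_0/R<1/4$. Consider the difference quotients
\[
\delta_N(t):=\frac NR\big(S_N(t+R\nu/N)-S_N(t)\big),
\]
which are bounded by Proposition~\ref{prop_lip}. We claim that for large $N$,
all $\abs{t}\leq r_0/2$ and all $j\in\Z$,
\begin{equation}\label{eq_ratchet}
\delta_N(t)>j-1+\epsilon\quad\Longrightarrow\quad\delta_N(t+R\nu/N)>j-\epsilon .
\end{equation}
Otherwise, apply Proposition~\ref{prop_laurent} to a convergent sequence of
points $t_N$ at which (\ref{eq_ratchet}) fails with a fixed $j$. The function
$\ell(r):=\max_\gamma(\log\abs{F_\gamma}+r\gamma\cdot\nu)$ is convex and
piecewise affine, with integer slopes. By (\ref{eq_trop}), its mean slope on
$[0,R]$ is at least $j-1+\epsilon-2K_0/R>j-1$. Its slope on $[R,\infty)$ is
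therefore at least $j$. Using (\ref{eq_trop}) again,
$\lim\delta_N(t_N+R\nu/N)\geq j-2K_0/R>j-\epsilon$, a contradiction.

Along a progression $t+kR\nu/N$ in the ball, let $j_k$ be the integer for which
the $k$th quotient lies in $(j_k-1+\epsilon,j_k+\epsilon]$. By
(\ref{eq_ratchet}), $j_{k+1}\geq j_k$, and in case of equality the $(k+1)$st
quotient is within $\epsilon$ of $j_k$. As $j_k$ is bounded, equality fails only
a bounded number of times. Let $N\to\infty$ and then $R\to\infty$. We find that
on every segment of direction $\nu$, the function $S$ is convex and piecewise
affine with integer slopes.

Since $\nu$ is arbitrary and $S$ is Lipschitz, $S$ is convex, and its gradient
lies in a finite subset of $\Z^{2g}$ wherever it exists. Such a function is the
maximum of its finitely many tangent planes. This proves (i).

For (ii), let $\gamma_0$ be the gradient of $S$ near $t_*$, and let $F$ be any
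limit given by Proposition~\ref{prop_laurent} for $t_N:=t(\rho_N)$. Suppose that
$F_\gamma\neq0$ for some $\gamma\neq\gamma_0$. Take $\nu:=\gamma-\gamma_0$ and
$j:=\gamma_0\cdot\nu+1\leq\gamma\cdot\nu$. The slope of $\ell$ is eventually at
least $j$. By (\ref{eq_trop}), there is a fixed $k$ such that
$\delta_N(t_N+kR\nu/N)>j-\epsilon$ for large $N$. By (\ref{eq_ratchet}), the
same holds at all later points of the progression in the ball. So the derivative
of $S$ at $t_*$ in the direction $\nu$ is at least
$j-\epsilon>\gamma_0\cdot\nu$, a contradiction.

Thus $F=F_{\gamma_0}\e^{\gamma_0\cdot\zeta}$ with $F_{\gamma_0}\neq0$. By
(\ref{eq_tconv}), $\e^{-NS_N(t_N)}\abs{D_N(\rho_N)}\to\abs{F_{\gamma_0}}$ along
the subsequence. Every subsequence has a further subsequence of this kind, and
(ii) follows.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

The norms of $T_N$ are bounded. We may therefore assume that $\mu_N\to\mu$
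weakly, so that $\frac1N\log\abs{\det(T_N-E)}$ converges in $L^1_{\mathrm{loc}}$
to the logarithmic potential of $\mu$.

For each $E_0\in\C\setminus Z$, carry out the construction above and choose a
small disk $\mathbb{D}$ around $E_0$ on which $\abs{\re I(b_E)}<r_0/2$.
Countably many such disks cover $\C\setminus Z$. By Proposition~\ref{prop_lip},
the Arzel\`a--Ascoli argument and a diagonal procedure, there is a subsequence
along which $S_N\to S$ uniformly for each of them.

Fix one of the disks. By Proposition~\ref{prop_slopes} (i), after absorbing a
constant into the $a_\gamma$,
\begin{equation}
u(E):=\log\kappa(0)+S(\re I(b_E))
=\max_{\gamma\in\mathcal{A}}\big(a_\gamma+\re I_\gamma(E)\big),
\qquad E\in\mathbb{D}.
\end{equation}
Let $\Gamma_{\mathbb{D}}$ be the set where the maximum is attained by more than
one $\gamma$. By admissibility, $\re I_{\gamma-\gamma'}$ is a non-constant
harmonic function whenever $\gamma\neq\gamma'$. Hence $\Gamma_{\mathbb{D}}$ is a
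closed semianalytic subset of $\mathbb{D}$ of dimension at most one. In
particular, it has zero area.

Let $E_N\to E\in\mathbb{D}\setminus\Gamma_{\mathbb{D}}$. Then $S$ is affine near
$\re I(b_E)$, and Proposition~\ref{prop_slopes} (ii) applies to
$\rho_N=\sigma(1/N,b_{E_N})$. Together with (\ref{eq_restr}), it shows that
\begin{equation}\label{eq_noeig}
E_N\notin\spec(T_N)\text{ for large }N,\qquad
\frac1N\log\abs{\det(T_N-E_N)}\to u(E).
\end{equation}
The potential of $\mu$ thus equals $u$ almost everywhere in $\mathbb{D}$. Both
functions are subharmonic, so they agree everywhere in $\mathbb{D}$. This proves
(ii).

Clearly, $u$ is harmonic off $\Gamma_{\mathbb{D}}$. It is not harmonic near any
point of $\Gamma_{\mathbb{D}}$: by the minimum principle, it would then coincide
with two different functions $a_\gamma+\re I_\gamma$. Hence
$\Gamma_{\mathbb{D}}=\mathbb{D}\cap\supp\mu$. Set
$\Gamma:=\supp\mu\setminus Z$. By weak convergence, each point of $\Gamma$ is a
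limit of eigenvalues. By (\ref{eq_noeig}), the eigenvalues accumulate nowhere
outside $\Gamma\cup Z$. This proves (i).

Since $u$ is continuous, $\mu$ has no atoms off $Z$, and $\Gamma$ has no
isolated points. Being semianalytic, $\Gamma$ is a locally finite union of
analytic arcs. After subdividing, $u$ is given on the two sides of an arc by two
different classes $\gamma'$ and $\gamma''$. With $\gamma:=\gamma'-\gamma''$, the
function $\re I_\gamma$ is constant on the arc, and the normal derivative of $u$
jumps across it by $\abs{I_\gamma'}$. Therefore
$\mu=\frac{1}{2\pi}\Delta u=\frac{1}{2\pi}\abs{\ud I_\gamma}$ there, which
proves (iii). \qed

\begin{proof}[Proof of Corollary \ref{coro_main}]
Each set $\Gamma\cup Z$ given by the theorem is compact and has zero area. So
every limit point of $(\mu_N)$ is singular. If (\ref{eq_area}) failed, there
would be $N_k\to\infty$ and $\delta_k\to0$ along which the areas stay bounded
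below. Along a subsequence, however, the sets in question eventually lie in any
given neighborhood of some $\Gamma\cup Z$, a contradiction. Finally, if the real
analytic Jacobian of $f$ is not identically zero, it vanishes only on a null
set. The image of the Haar measure is then absolutely continuous, and cannot be
a limit point of $(\mu_N)$.
\end{proof}

\section{Some facts on admissible symbols}\label{sec_generic}

It remains to show that the hypothesis of Theorem~\ref{thm_main} is generic. We
use standard Picard--Lefschetz theory \cite{La}.

\begin{prop}\label{prop_generic}
The symbol $f$ is admissible if
\begin{itemize}
\item[(a)] the four coefficients $c_{\pm m,\pm n}$ are non-zero, and the four
Laurent polynomials $\sum_jc_{j,\pm n}x^j$ and $\sum_kc_{\pm m,k}y^k$ have
simple zeros;
\item[(b)] the critical points of $f$ in $(\C^*)^2$ are non-degenerate and have
distinct critical values.
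\end{itemize}
These conditions hold outside a proper algebraic subset of the space of
coefficients.
\end{prop}

\begin{proof}
By (a), the curves $C_E$ meet the four lines $x=0,\infty$ and $y=0,\infty$
transversally, in a fixed finite set of points which does not contain any of the
four corners. The surface $\Sigma:=\{(p,E):p\in C_E\}$ is therefore smooth. Its
projection to $E\in\C$ is proper, and has only the critical points of $f$. By
(b), it is a Lefschetz fibration.

The surface $\Sigma$ is the union of $(\C^*)^2$ and the curves $\{p\}\times\C$,
with $p$ in that finite set. So $H_1((\C^*)^2,\Z)$ maps onto $H_1(\Sigma,\Z)$.
The former group is generated by small loops around those curves, whence
$H_1(\Sigma,\Z)=0$. Up to homotopy, $\Sigma$ is obtained from a smooth fiber by
attaching disks along the vanishing cycles. Consequently, these cycles generate
$H_1(C_E,\Z)$.

Suppose that $I_\gamma'\equiv0$, and let $\delta$ be a vanishing cycle. Continue
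this identity around the corresponding critical value. By the Picard--Lefschetz
formula, $\langle\gamma,\delta\rangle I_\delta'\equiv0$. But as $E$ tends to the
critical value, $I_\delta'$ tends to the residue of $\ud x/(xy\,\partial_yf)$ on
a branch of the node, which is non-zero. Thus $\langle\gamma,\delta\rangle=0$
for every $\delta$, and $\gamma=0$.

The symbols satisfying (a) and (b) form a constructible set, so it suffices to
show that it is dense. Condition (a) is open and dense. By Sard's theorem,
$f+\lambda_1x+\lambda_2y$ has only non-degenerate critical points for generic
$(\lambda_1,\lambda_2)$. The gradient of a critical value with respect to
$(\lambda_1,\lambda_2)$ is the critical point $(x,y)$ itself. Different critical
points therefore have different values for generic $(\lambda_1,\lambda_2)$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem_moduli}}\label{app_moduli}

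We use the following form of Beilinson's theorem \cite{Be,Bo}. The line bundles
$\mathcal{O}(-i,-j)$, $i,j\in\{0,1\}$, form a full strong exceptional collection
on $\PP^1\times\PP^1$. The derived category of coherent sheaves is thereby
equivalent to that of the representations of the square quiver with double
arrows $X_k,Y_l$ and relations (\ref{eq_rel}) at $q=1$. For line bundles of
degree $k_0$ on smooth curves of bidegree $(d_1,d_2)$, viewed as sheaves on the
surface, this gives
\begin{equation}\label{eq_ext}
\Ext^p(W(L),W(L'))=\Ext^p_{\PP^1\times\PP^1}(L,L'),\qquad p\geq0 .
\end{equation}
We have $\Hom(L,L)=\C$. By Serre duality, $\Ext^2(L,L)$ is dual to
$\Hom(L,L(-2,-2))=0$. The Riemann--Roch theorem then yields
\begin{equation}\label{eq_dim}
\dim\Ext^1(L,L)=1+C\cdot C=1+2d_1d_2 .
\end{equation}

Fix the spaces $W_{ij}$. The quiver has no paths of length three, so the groups
$\Ext^p(W,W)$ are the cohomology of the complex
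\[
\bigoplus_{i,j}\mathrm{End}(W_{ij})\longrightarrow
\bigoplus_{\text{arrows}}\Hom(W_{\mathrm{tail}},W_{\mathrm{head}})
\longrightarrow\Hom(W_{00},W_{11})^4 .
\]
The first map is the infinitesimal action of
$\mathcal{G}:=\prod\mathrm{GL}(W_{ij})/\C^*$, and the second is the differential
of the relations at fixed $q$. At $W(L)$ the second map is onto. By the implicit
function theorem, the solutions $(h,X,Y)$ of (\ref{eq_rel}) with
$q=\e^{2\pi ih}$ form a manifold near $(0,W(L))$, on which $h$ is a submersion.

Choose a compact set of solutions representing exactly the systems $W(L)$ with
$L\in J_0$. We claim that in a small neighborhood of this set, every non-zero
homomorphism between two systems is invertible. Otherwise, a limit of
non-invertible homomorphisms of norm one would be a non-zero, non-invertible
homomorphism $W(L)\to W(L')$. This contradicts (\ref{eq_ext}), because a
non-zero map between line bundles of the same degree on $C_0$ is an isomorphism.

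The claim persists on the $\mathcal{G}$-saturation of the neighborhood. There,
all endomorphisms are scalar, so $\mathcal{G}$ acts freely. The action is also
proper: if two convergent sequences of systems are related by isomorphisms of
norm one, then any limit of these is non-zero, hence invertible. The quotient
$\mathcal{M}$ is therefore a complex manifold, the quotient map has local
holomorphic sections, and $h$ is a submersion on $\mathcal{M}$.

By (\ref{eq_dim}), $\mathcal{M}_0$ has dimension $1+2d_1d_2$. The manifold of
pairs $(C,L)$ has the same dimension, namely $(d_1+1)(d_2+1)-1+g$. Near $J_0$,
the map $(C,L)\mapsto W(L)$ is holomorphic, since the spaces $H^0(L(i,j))$ have
constant dimension. It is injective by Beilinson's equivalence. It is thus an
open embedding. Removing from $\mathcal{M}$ the closed subset of $\mathcal{M}_0$
lying outside its image completes the proof. \qed

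\end{document}
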